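\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\Msa}{\mathcal M_{\mathrm{sa}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sN}{\mathsf N}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title[Euclidean distortion in the trace class]{Euclidean Distortion of Finite Subsets of the Trace Class and of Noncommutative $L_p$ Spaces}
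\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arora, Lee and Naor embedded every $n$-point subset of $L_1$ into Hilbert space with distortion $O(\sqrt{\log n}\log\log n)$. We prove the same bound for the trace class $S_1$, and for the predual of every von Neumann algebra. It is optimal up to the factor $\log\log n$. The bound previously available for $S_1$ was Bourgain's $O(\log n)$, which holds for all metric spaces. For $1<p<\infty$ we show that the largest Euclidean distortion of an $n$-point subset of the Schatten class $S_p$, or of any infinite-dimensional noncommutative $L_p$ space, has exact order
\[
 (\log n)^{|1/2-1/p|}.
\]
Both proofs run a heat flow on the dual witness for non-embeddability and bound its total entropy production by $\log n$. At $p=1$ this is combined with a power map of exponent $1-O(1/\log\log n)$. For $p>1$ it is combined with two estimates for operator-valued Riesz transforms.
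\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

The metric $X_p$ inequality of Naor and Schechtman gives lower bounds on the distortion needed to embed finite subsets of one $L_p$ space or Schatten class into another \cite{NS,Naor}. For $L_p$, its scaling parameter and the order of its constant are now both known \cite{Naor,ZY,Areshidze}. Inequalities of this kind test special configurations, such as cubes and grids. They leave open how badly an \emph{arbitrary} $n$-point subset can embed. We study this question for noncommutative $L_p$ spaces and a Hilbert target. Since every $L_r$ contains Hilbert space, the answer also limits what any such inequality can prove.

For a finite metric space $(V,d)$ and a Banach space $Y$, let $c_Y(V)$ be the infimum of those $D$ for which some $F:V\to Y$ satisfies $d(x,y)\leq\norm{F(x)-F(y)}\leq Dd(x,y)$ for all $x,y$. Let $c_Y^n(X)$ be the supremum of $c_Y(V)$ over subsets $V\subseteq X$ with at most $n$ points. We abbreviate $c_{\ell_2}$ to $c_2$. Bourgain's theorem \cite{Bourgain} gives $c_2^n(X)\lesssim\log n$ for every $X$. For a von Neumann algebra $\M$, let $L_p(\M)$ be its noncommutative $L_p$ space. The algebra $B(\ell_2)$ gives the Schatten class $S_p$, and $L_1(\M)$ is the predual of $\M$. Implied constants are universal, except for the dependence shown in subscripts.

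The main result concerns the endpoint $p=1$.

\begin{theorem}[Finite subsets of the trace class]\label{thm:one}
For every von Neumann algebra $\M$ and every $n\geq3$,
\[
 c_2^n(L_1(\M))\lesssim\sqrt{\log n}\,\log\log n.
\]
In particular, $\sqrt{\log n}\lesssim c_2^n(S_1)\lesssim\sqrt{\log n}\log\log n$.
\end{theorem}

For example, the trace distances between any $n$ quantum states are Euclidean up to this factor, whatever the dimension of the system. For commutative $\M$, Theorem~\ref{thm:one} is due to Arora, Lee and Naor \cite{ALN}, and Chang, Naor and Ren removed the factor $\log\log n$ in that case \cite{CNR}. Those proofs use the embedding of $(L_1,\norm{\cdot}_1^{1/2})$ into Hilbert space, which has no counterpart for $S_1$.

For the other exponents there is no lower-order loss.

\begin{theorem}[Sharp growth for $1<p<\infty$]\label{thm:p}
If $1<p<\infty$ and $L_p(\M)$ is infinite-dimensional, then for every $n\geq3$,
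\[
 c_2^n(L_p(\M))\asymp_p(\log n)^{|1/2-1/p|}.
\]
The constants do not depend on $\M$.
\end{theorem}

A $k$-dimensional subspace of $L_p$ is $k^{|1/2-1/p|}$-isomorphic to Hilbert space by a theorem of Lewis \cite{Lewis}, which Tomczak-Jaegermann extended to $S_p$ \cite{TJ}. Theorems~\ref{thm:one} and~\ref{thm:p} give the metric form of her theorem, with $\log n$ in the role of the dimension. The commutative case of Theorem~\ref{thm:p} is the estimate asked for by Naor and Ren \cite[Section~1.1.1]{NR}.

Both proofs start from semidefinite duality. An obstruction to Euclidean embedding is a pair of weighted graphs, one of whose Dirichlet forms dominates the other. The heat flow of the dominating graph produces total entropy at most $\log n$, and this quantity plays the role of the dimension. For $p=1$ we localize to clusters that involve only a polylogarithmic range of distances. In that range a ball of $L_1(\M)$ cannot be distinguished from a ball of $L_q(\M)$ with $q-1\asymp1/\log\log n$. In $L_q(\M)$ the increments of a resolvent are dominated by those of a Hilbert-valued map of controlled energy. The entropy spent in different ranges of distances adds up to $O(\log n)$.

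Section~\ref{sec:tools} contains the duality, entropy and operator inequalities. Section~\ref{sec:one} proves the upper bound at $p=1$, and Section~\ref{sec:p} proves it for $1<p<\infty$. These two sections are independent of each other. Section~\ref{sec:opt} gives the lower bounds and the consequences for other targets. Section~\ref{sec:context} describes the origin of the methods and what remains open.

\section{Dirichlet forms, entropy and power maps}\label{sec:tools}

\subsection{Reductions and notation}

By Haagerup's reduction theorem \cite[Theorem~3.1]{HJX}, every finite subset of a noncommutative $L_p$ space embeds with distortion arbitrarily close to $1$ into $L_p(\M,\tau)$ for some $\M$ with a faithful normal finite trace $\tau$. We fix such a pair, so that $\norm x_p^p=\tau(|x|^p)$. By density, the points to be embedded may be taken in $\M$. For $S_p$ it is enough to consider matrix algebras. We write $\Msa$ for the self-adjoint part of $\M$.

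Let $\mu_t(x)$ denote the generalized singular values of $x$, and put $\sN(x;\lambda)=\tau(\1_{(\lambda,\infty)}(|x|))$. We use the following standard facts \cite{FK}. For $\lambda,\lambda'\geq0$,
\begin{equation}\label{eq:N}
 \sN(x+y;\lambda+\lambda')\leq\sN(x;\lambda)+\sN(y;\lambda').
\end{equation}
One has $\mu_t(xyz)\leq\norm x_\infty\mu_t(y)\norm z_\infty$. For each $T>0$, the functional $x\mapsto\int_0^T\mu_t(x)\,dt$ is a norm, and $\int_0^T\mu_t(xy)\,dt\leq\int_0^T\mu_t(x)\mu_t(y)\,dt$. Finally, if $g$ is nonincreasing and $\int_0^T\mu_t(x)\,dt\leq\int_0^Tg$ for all $T$, then $\norm x_r\leq\norm g_r$ for $r\geq1$.

Let $V$ be a finite set, and let $E$ be the set of its unordered pairs, each given a fixed orientation. For $e=(x,y)$ put $\nabla u(e)=u(x)-u(y)$. A \emph{weight} is a function $a:E\to[0,\infty)$. For Hilbert-valued $u$ set
\[
 \cE_a(u)=\sum_{e\in E}a_e\norm{\nabla u(e)}^2.
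\]
We write $a\preceq w$ if $\cE_a\leq\cE_w$ on real functions. The same inequality then holds for Hilbert-valued functions. By \cite{LLR}, a metric $d$ on $V$ satisfies $c_2(V)\leq D$ if and only if
\begin{equation}\label{eq:LLR}
 \sum_ea_ed(e)^2\leq D^2\sum_ew_ed(e)^2
 \qquad\text{whenever }a\preceq w.
\end{equation}
By continuity it suffices to consider strictly positive $w$, and we always do so.

Given $w$ and a strictly positive measure $m$ on $V$, define
\[
 Lu(x)=\frac1{m(x)}\sum_{y\neq x}w_{xy}\bigl(u(x)-u(y)\bigr),\qquad
 P_t=e^{-tL},\qquad Q_t=(I+tL)^{-1}.
\]
The operator $L$ is self-adjoint on $L_2(m)$ and $\langle Lu,u\rangle=\cE_w(u)$. Both $P_t$ and $Q_t=\int_0^\infty e^{-s}P_{st}\,ds$ are Markov operators. The entries of $P_t$ are denoted by $P_t(x,y)$.

\subsection{Entropy and displacement}

\begin{lemma}[Entropy production]\label{lem:entropy}
If $\varnothing\neq B\subseteq V$ and $p_t=P_t\1_B/m(B)$, then
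\[
 \int_0^\infty\cE_w(\sqrt{p_t})\,dt\leq\frac14\log\frac{m(V)}{m(B)}.
\]
\end{lemma}

\begin{proof}
For $t>0$ the function $p_t$ is strictly positive. The inequality $4(\sqrt r-\sqrt s)^2\leq(r-s)(\log r-\log s)$ gives
\[
 4\cE_w(\sqrt{p_t})\leq\langle Lp_t,\log p_t\rangle
 =-\frac d{dt}\sum_xm(x)p_t(x)\log p_t(x).
\]
The last sum equals $-\log m(B)$ at $t=0$ and tends to $-\log m(V)$.
\end{proof}

The next lemma bounds the speed of the chain by the entropy of a partition.

\begin{lemma}[Displacement]\label{lem:displacement}
Let $\varrho$ be a pseudometric on $V$ with $\sum_{y\ne x}w_{xy}\varrho(x,y)^2\leq m(x)$ for all $x$. Let $\mathcal B$ be a partition of $V$ into sets of $\varrho$-diameter at most $\delta$, and put
\begin{equation}\label{eq:Lambda}
 \Lambda=\sum_{B\in\mathcal B}m(B)\log\frac{m(V)}{m(B)}.
\end{equation}
There is a nondecreasing function $Y\geq0$ with $\int_0^\infty Y(t)^2t^{-2}\,dt\leq\Lambda$ such that, for all $t>0$,
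\[
 \Bigl(\sum_{x,y}m(x)P_t(x,y)\varrho(x,y)^2\Bigr)^{1/2}
 \leq2(\delta+\sqrt t)\sqrt{m(V)}+2Y(t).
\]
\end{lemma}

\begin{proof}
For $B\in\mathcal B$ choose $z_B\in B$, and put $\varrho_B=\varrho(z_B,\cdot)$ and $p^B_t=P_t\1_B/m(B)$. Define
\[
 I(t)=\sum_Bm(B)\cE_w\Bigl(\sqrt{p_t^B}\Bigr),\qquad
 Y(t)=\int_0^t\sqrt{I(s)}\,ds.
\]
Hardy's inequality and Lemma~\ref{lem:entropy} give $\int_0^\infty Y^2t^{-2}\,dt\leq4\int_0^\infty I\leq\Lambda$.

Let $\sigma(t)=\sum_Bm(B)\langle p_t^B,\varrho_B^2\rangle$, so that $\sigma(0)\leq\delta^2m(V)$. Fix $B$ and $t$, and write $p=p_t^B$. Label a pair $e=\{x,y\}$ so that $p(x)\geq p(y)$. Its contribution to $\frac d{dt}\langle p_t^B,\varrho_B^2\rangle$ is
\begin{align*}
 w_e\bigl(p(x)-p(y)\bigr)\bigl(\varrho_B(y)^2-\varrho_B(x)^2\bigr)
 &\leq w_e\bigl(p(x)-p(y)\bigr)\bigl(2\varrho_B(x)\varrho(e)+\varrho(e)^2\bigr)\\
 &\leq4w_e|\nabla\sqrt p(e)|\sqrt{p(x)}\,\varrho_B(x)\varrho(e)+w_ep(x)\varrho(e)^2.
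\end{align*}
Sum over $e$, and over $B$ with the weights $m(B)$. The Cauchy--Schwarz inequality and the hypothesis on $\varrho$ yield $\sigma'\leq4\sqrt{I\sigma}+m(V)$. Hence
\[
 \frac d{dt}\sqrt{\sigma(t)+tm(V)}\leq2\sqrt{I(t)}+\sqrt{m(V)/t},
\]
and so $\sqrt{\sigma(t)}\leq(\delta+2\sqrt t)\sqrt{m(V)}+2Y(t)$. For $x\in B$ we have $\varrho(x,y)\leq\delta+\varrho_B(y)$. Minkowski's inequality now proves the lemma.
\end{proof}

\subsection{Power maps with uniform constants}

Put $\phi_\gamma(x)=\sgn(x)|x|^\gamma$. Estimates of the following form are due to Birman, Koplienko and Solomyak \cite{BKS} and to Ricard \cite{Ricard}. We include a proof because we need constants that stay bounded as the exponent tends to $1$.

\begin{lemma}[Power maps]\label{lem:power}
Let $x,y\in\Msa$.
\begin{enumerate}
\item[(i)] If $1/2\leq\theta<1$, then $\norm{\phi_\theta(x)-\phi_\theta(y)}_{1/\theta}\leq3\norm{x-y}_1^\theta$.
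\item[(ii)] If $1<\gamma\leq3/2$, $r\geq1$ and $\norm x_{\gamma r},\norm y_{\gamma r}\leq1$, then $\norm{\phi_\gamma(x)-\phi_\gamma(y)}_r\leq4\norm{x-y}_{\gamma r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v=x-y$, and write $\re z=(z+z^*)/2$. For (i), use
\[
 \phi_\theta(x)=c\int_0^\infty\re(x+is)^{-1}s^\theta\,ds,
 \qquad c=\frac2\pi\cos\frac{\pi\theta}2\leq1-\theta.
\]
The singular values of $(x+is)^{-1}-(y+is)^{-1}=-(x+is)^{-1}v(y+is)^{-1}$ are at most $\min\{2/s,\mu_t(v)/s^2\}$. For $u\geq0$,
\[
 c\int_0^\infty\min\Bigl\{\frac2s,\frac u{s^2}\Bigr\}s^\theta\,ds
 =\frac{2^{1-\theta}c}{\theta(1-\theta)}u^\theta\leq3u^\theta.
\]
Thus $\int_0^T\mu_t(\phi_\theta(x)-\phi_\theta(y))\,dt\leq3\int_0^T\mu_t(v)^\theta\,dt$ for all $T$, which proves (i).

For (ii), put $\eps=\gamma-1$ and use
\[
 \phi_\gamma(x)=c'\int_0^\infty\bigl(x-s^2\re(x+is)^{-1}\bigr)s^{\eps-1}\,ds,
 \qquad c'=\frac2\pi\sin\frac{\pi\eps}2\leq\eps.
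\]
The operators $A_s=is(x+is)^{-1}$ and $B_s=is(y+is)^{-1}$ are contractions. The difference of the bracketed expressions for $x$ and $y$ is the real part of
\[
 v-A_svB_s=(1-A_s)v+A_sv(1-B_s).
\]
We have $\mu_t(1-A_s)\leq\min\{1,\mu_t(x)/s\}$, and the same bound holds for $B_s$ with $y$ in place of $x$. Also $c'\int_0^\infty\min\{1,u/s\}s^{\eps-1}\,ds\leq2u^\eps$. Therefore
\[
 \int_0^T\mu_t\bigl(\phi_\gamma(x)-\phi_\gamma(y)\bigr)\,dt
 \leq2\int_0^T\mu_t(v)\bigl(\mu_t(x)^\eps+\mu_t(y)^\eps\bigr)\,dt.
\]
H\"older's inequality with $\frac1r=\frac1{\gamma r}+\frac\eps{\gamma r}$ proves (ii).
\end{proof}

\section{The trace class}\label{sec:one}

\subsection{Hilbertian domination of resolvents}

For $v:V\to\M$ write $\norm v_{2,q}^2=\sum_xm(x)\norm{v(x)}_q^2$.

\begin{proposition}[Resolvent estimate]\label{prop:resolvent}
Let $1<q\leq3/2$, $t>0$ and $v:V\to\Msa$. There is a Hilbert-valued map $\Psi$ on $V$ such that
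\[
 \norm{\nabla Q_tv(e)}_q\leq\norm{\nabla\Psi(e)}\quad(e\in E),
 \qquad
 \cE_w(\Psi)\lesssim\frac{\norm v_{2,q}^2}{(q-1)t}.
\]
\end{proposition}

\begin{proof}
Write a positive element of $\M$ as $x=\alpha\xi$, where $\alpha\geq0$, $\xi\geq0$ and $\norm\xi_q=1$. Set
\[
 \Theta x=\alpha\xi^{q/2}\in L_2(\M),\qquad
 \cJ x=\alpha\xi^{q-1}\in L_{q/(q-1)}(\M).
\]
Both have norm $\alpha$ in the spaces indicated. If $y=\beta\zeta$ is written in the same way, then
\begin{align*}
 \norm{\Theta x-\Theta y}_2^2&=(\alpha-\beta)^2+\alpha\beta\norm{\xi^{q/2}-\zeta^{q/2}}_2^2,\\
 \tau\bigl((x-y)(\cJ x-\cJ y)\bigr)&=(\alpha-\beta)^2+\alpha\beta\,\tau\bigl((\xi-\zeta)(\xi^{q-1}-\zeta^{q-1})\bigr).
\end{align*}
For scalars $r,s\geq0$, the Cauchy--Schwarz inequality gives
\[
 (r^{q/2}-s^{q/2})^2\leq\frac{q^2}{4(q-1)}(r-s)(r^{q-1}-s^{q-1}).
\]
Left multiplication by $\xi$ and right multiplication by $\zeta$ commute on $L_2(\M)$. Integrating the scalar inequality against their joint spectral measure at the vector $1$, we obtain
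\begin{equation}\label{eq:SV}
 \norm{\Theta x-\Theta y}_2^2\leq\frac1{q-1}\tau\bigl((x-y)(\cJ x-\cJ y)\bigr).
\end{equation}
Two applications of Lemma~\ref{lem:power}(ii) with $\gamma=\sqrt{2/q}$ give $\norm{\xi-\zeta}_q\leq16\norm{\xi^{q/2}-\zeta^{q/2}}_2$. Consequently,
\begin{equation}\label{eq:Theta-lower}
 \norm{x-y}_q\leq|\alpha-\beta|+\sqrt{\alpha\beta}\,\norm{\xi-\zeta}_q\leq17\norm{\Theta x-\Theta y}_2.
\end{equation}

Suppose first that $v\geq0$. Then $u=Q_tv\geq0$. Pairing the equation $u+tLu=v$ with $\cJ u$ gives
\[
 t\sum_ew_e\,\tau\bigl(\nabla u(e)\,\nabla(\cJ u)(e)\bigr)
 \leq\norm v_{2,q}\norm u_{2,q}-\norm u_{2,q}^2\leq\tfrac14\norm v_{2,q}^2.
\]
By \eqref{eq:SV} and \eqref{eq:Theta-lower}, the map $\Psi=17\,\Theta u$ has the required properties. In general, decompose $v=v_+-v_-$ pointwise and take $\sqrt2$ times the direct sum of the two resulting maps.
\end{proof}

\subsection{Embedding one cluster}

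\begin{proposition}[Local embedding]\label{prop:local}
Let $V,w,m,\varrho,\mathcal B,\delta,\Lambda$ be as in Lemma~\ref{lem:displacement}, with $\delta>0$, and let $K\geq2$. Suppose that $f:V\to\Msa$ and that $d(x,y)=\norm{f(x)-f(y)}_1$ satisfies
\[
 d\leq\varrho+\delta,\qquad d\leq2K^3\delta.
\]
Then there are a Hilbert-valued map $\Psi$ and a function $\eta\geq0$ on $V$ such that
\begin{align}
 d(x,y)&\leq\norm{\Psi(x)-\Psi(y)}+\eta(x)+\eta(y)\qquad(x,y\in V),\label{eq:local-lower}\\
 \cE_w(\Psi)&\lesssim(\log K)^2\bigl(\Lambda+m(V)\log K\bigr),\label{eq:local-energy}\\
 \sum_xm(x)\eta(x)^2&\lesssim\delta^2\bigl(\Lambda+m(V)\log K\bigr).\label{eq:local-error}
\end{align}
\end{proposition}

\begin{proof}
Put $R=2K^3\delta$. Define $\theta=1/q$ by $(R/\delta)^{1-\theta}=2$. Then $1<q\leq4/3$ and $1/(q-1)\lesssim\log K$. Fix $z\in V$ and set
\[
 F(x)=R\,\phi_\theta\Bigl(\frac{f(x)-f(z)}R\Bigr).
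\]
Then $\norm{F(x)}_q\leq R$. Lemma~\ref{lem:power} and the choice of $\theta$ give
\begin{equation}\label{eq:F}
 \tfrac14d(e)\leq\norm{\nabla F(e)}_q\leq3R^{1-\theta}\bigl(d(e)+\delta\bigr)^\theta\leq6\bigl(\varrho(e)+2\delta\bigr).
\end{equation}

Let $t_j=2^j\delta^2$ for $0\leq j\leq J$, where $J\asymp\log K$ is the least integer with $t_J\geq R^2$. By \eqref{eq:F}, Jensen's inequality and Lemma~\ref{lem:displacement},
\[
 \norm{F-P_tF}_{2,q}\lesssim(\delta+\sqrt t)\sqrt{m(V)}+Y(t).
\]
Since $Y$ is nondecreasing, for every $s>0$ we have
\[
 \sum_{j=0}^J\frac{Y(st_j)^2}{t_j}
 \leq2s\sum_{j=0}^J\int_{st_j}^{2st_j}\frac{Y(t)^2}{t^2}\,dt\leq2s\Lambda.
\]
Thus $\sum_jt_j^{-1}\norm{F-P_{st_j}F}_{2,q}^2\lesssim(1+s)(\Lambda+m(V)\log K)$. Integrating against $e^{-s}ds$ and using convexity, we get
\begin{equation}\label{eq:LP}
 \sum_{j=0}^J\frac{\norm{F-Q_{t_j}F}_{2,q}^2}{t_j}\lesssim\Lambda+m(V)\log K.
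\end{equation}
Put $\eta(x)=4\norm{F(x)-Q_{t_0}F(x)}_q$. The term $j=0$ of \eqref{eq:LP} gives \eqref{eq:local-error}.

The resolvent identity $Q_t-Q_{2t}=\frac12Q_t(I-Q_{2t})$ shows that
\[
 Q_{t_0}F=\sum_{j=0}^JQ_{t_j}v_j,\qquad
 v_j=\tfrac12(F-Q_{t_{j+1}}F)\quad(j<J),\qquad v_J=F.
\]
Let $\Psi_j$ be the map given by Proposition~\ref{prop:resolvent} for $v_j$ and $t_j$. Set $\Psi=4\sqrt{J+1}\,\bigoplus_j\Psi_j$. The first inequality in \eqref{eq:F} and the Cauchy--Schwarz inequality give \eqref{eq:local-lower}. Finally,
\[
 \cE_w(\Psi)\lesssim\frac{J+1}{q-1}\sum_{j=0}^J\frac{\norm{v_j}_{2,q}^2}{t_j}.
\]
The terms with $j<J$ are controlled by \eqref{eq:LP}, and the last term of the sum is at most $m(V)$. This proves \eqref{eq:local-energy}.
\end{proof}

\subsection{Gluing the clusters and the scales}

We use two classical tools. The first is the existence of padded partitions \cite{CKR,FRT}. For every pseudometric space with $n\geq3$ points and every $R>0$, there is a random partition $\cP$ into sets of diameter at most $R$ such that
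\begin{equation}\label{eq:CKR}
 \Pp\bigl(B(x,r)\not\subseteq\cP(x)\bigr)\lesssim\frac{r\log n}R
 \qquad\text{for all $x$ and all $r>0$}.
\end{equation}
Here $B(x,r)$ is the closed ball and $\cP(x)$ is the part containing $x$.

The second is Schoenberg's truncation \cite{Schoenberg}. The kernel $r^2\exp(-\norm{u-v}^2/2r^2)$ is positive definite on a Hilbert space. Hence there is a Hilbert-valued map $\Gamma_r$ on that space with
\begin{equation}\label{eq:Gamma}
 \norm{\Gamma_ru}=r,\qquad
 2^{-1/2}\min\{r,\norm{u-v}\}\leq\norm{\Gamma_ru-\Gamma_rv}\leq\norm{u-v}.
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:one}]
The map $x\mapsto\frac12\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$ is an $L_1$ isometry into the self-adjoint part of $M_2(\M)$. We may therefore assume that $|V|=n\geq3$ and $d(x,y)=\norm{f(x)-f(y)}_1$ with $f:V\to\Msa$ injective. Let $a\preceq w$. We verify \eqref{eq:LLR}. Put
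\[
 K=\kappa\log n,\qquad N=\Bigl\lceil\frac{\log n}{\log K}\Bigr\rceil,
\]
where $\kappa\geq2$ is a universal constant to be chosen. Until it is chosen, implied constants do not depend on $\kappa$.

\emph{Step 1: reduction to $N$ ranges of distances.}
For $i\in\Z$, give a pair $e$ the length $0$ if $d(e)\leq K^{(i-1)N-1}$, and the length $d(e)$ otherwise. Let $\varrho_i$ be the minimum of the resulting shortest-path pseudometric and the constant $K^{(i+1)N+2}$. Then $\varrho_i\leq d$. A simple path has fewer than $n\leq K^N$ edges, so
\begin{equation}\label{eq:rho}
 d(e)\leq\varrho_i(e)+K^{iN-1}\qquad\text{whenever }\varrho_i(e)<K^{(i+1)N+2}.
\end{equation}
For a fixed pair $e$, only $O(1)$ indices satisfy $K^{(i-1)N-1}<d(e)\leq K^{(i+1)N+2}$. For larger $i$ we have $\varrho_i(e)=0$, and for smaller $i$ the upper bounds $K^{(i+1)N+2}<d(e)$ form a geometric sequence. Hence $\sum_i\varrho_i(e)^2\lesssim d(e)^2$. Let
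\[
 E_k=\{e:K^k\leq d(e)<K^{k+1}\},\qquad \mathcal I=\{iN,\ldots,(i+1)N-1\}.
\]
It suffices to prove, for each fixed $i$ and with $\varrho=\varrho_i$, that
\begin{equation}\label{eq:goal}
 A:=\sum_{k\in\mathcal I}\sum_{e\in E_k}a_ed(e)^2
 \lesssim(\log K)^2(\log n+\log K)\sum_ew_e\varrho(e)^2.
\end{equation}

We may assume $A>0$. Then $\varrho$ is not identically zero, by \eqref{eq:rho}. Multiply $a$ and $w$ by a common constant so that $\sum_ew_e\varrho(e)^2=1/6$. Define the probability measure
\begin{equation}\label{eq:m}
 m(x)=\sum_{e\ni x}w_e\varrho(e)^2
 +\frac1{6A}\sum_{k\in\mathcal I}\sum_{\substack{e\in E_k\\e\ni x}}a_ed(e)^2+\frac1{3n}.
\end{equation}

\emph{Step 2: nested partitions.}
For each integer $l$ with $iN-1\leq l\leq(i+1)N+1$, choose a random partition of $(V,\varrho)$ as in \eqref{eq:CKR} with $R=K^l$. Let $\cP_k$ be the common refinement of those with $l\geq k$. The partitions $\cP_k$ are nested, and the parts of $\cP_k$ have $\varrho$-diameter at most $K^k$. Summing \eqref{eq:CKR} over $l\geq k+2$ shows that, for large $\kappa$,
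\begin{equation}\label{eq:padding}
 \Pp\bigl(B_\varrho(x,K^{k+1})\not\subseteq\cP_{k+2}(x)\bigr)\leq\tfrac14
 \qquad(x\in V,\ k\in\mathcal I).
\end{equation}
Let $H(\cP)=-\sum_{C\in\cP}m(C)\log m(C)\in[0,\log n]$, and put $\Lambda_k=H(\cP_{k-1})-H(\cP_{k+2})$. These numbers telescope, so for every realization
\begin{equation}\label{eq:telescope}
 \sum_{k\in\mathcal I}(\Lambda_k+\log K)\leq3\log n+N\log K\leq Z:=4\log n+\log K.
\end{equation}

\emph{Step 3: one map for each range.}
Fix a realization and $k\in\mathcal I$. Put $\delta=K^{k-1}$ and $r=K^{k+1}$. For $C\in\cP_{k+2}$, restrict $w,m,\varrho,f$ to $C$, and let $\mathcal B$ consist of the parts of $\cP_{k-1}$ contained in $C$. The hypotheses of Proposition~\ref{prop:local} follow from \eqref{eq:rho} and \eqref{eq:m}. Let $\Psi_C$ and $\eta_C$ be the resulting maps. The sum over $C$ of the quantities \eqref{eq:Lambda} is $\Lambda_k$. For $x\in C$ define $\eta_k(x)=\eta_C(x)$ and
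\[
 \Phi_k(x)=\chi(x)\,\Gamma_r\Psi_C(x),\qquad
 \chi(x)=\min\{1,\varrho(x,V\setminus C)/r\},
\]
with $\chi=1$ if $C=V$. Different clusters are mapped into orthogonal subspaces.

If $e$ lies inside a cluster $C$, then $\norm{\nabla\Phi_k(e)}\leq\norm{\nabla\Psi_C(e)}+\varrho(e)$ by \eqref{eq:Gamma}. If $e=\{x,y\}$ joins two clusters, then $\norm{\nabla\Phi_k(e)}^2=r^2(\chi(x)^2+\chi(y)^2)\leq2\varrho(e)^2$. Since $a\preceq w$, the bounds \eqref{eq:local-energy} and \eqref{eq:local-error} give
\begin{equation}\label{eq:Phi}
 \begin{gathered}
 \cE_a(\Phi_k)\leq\cE_w(\Phi_k)\lesssim(\log K)^2(\Lambda_k+\log K),\\
 \sum_xm(x)\eta_k(x)^2\lesssim K^{2k-2}(\Lambda_k+\log K).
 \end{gathered}
\end{equation}

\emph{Step 4: summation.}
Let $e=\{x,y\}\in E_k$, so that $\varrho(e)\leq d(e)<r$. By \eqref{eq:padding}, with probability at least $1/2$ the points $x,y$ lie in the same cluster and $\chi(x)=\chi(y)=1$. On this event, \eqref{eq:local-lower} and \eqref{eq:Gamma} imply
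\[
 d(e)\leq\sqrt2\,\norm{\nabla\Phi_k(e)}+\eta_k(x)+\eta_k(y).
\]
Square, multiply by $a_e$, take expectations and sum. By \eqref{eq:m}, the pairs in $E_k$ that contain $x$ have total $a$-weight at most $6AK^{-2k}m(x)$. Thus \eqref{eq:Phi} and \eqref{eq:telescope} yield
\[
 A\lesssim\E\sum_{k\in\mathcal I}\Bigl[\cE_a(\Phi_k)+AK^{-2k}\sum_xm(x)\eta_k(x)^2\Bigr]
 \lesssim(\log K)^2Z+AK^{-2}Z.
\]
Since $Z\leq5K$, the last term can be absorbed into the left-hand side once $\kappa$ is large enough. This proves \eqref{eq:goal}. For this fixed $\kappa$ we have $\log K\lesssim\log\log n$, so \eqref{eq:LLR} holds with $D\lesssim\sqrt{\log n}\log\log n$.
\end{proof}

\section{Riesz transforms and the range \texorpdfstring{$1<p<\infty$}{1<p<infinity}}\label{sec:p}

In this section $|V|=n\geq3$ and $m$ is a probability measure. For $h:V\to\M$ put $\norm h_p^p=\sum_xm(x)\norm{h(x)}_p^p$. The Riesz transform is
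\[
 \mathcal Rh=\nabla L^{-1/2}h,
\]
where $L^{-1/2}$ is defined to vanish on constant functions. We estimate $\mathcal Rh$ against weights dominated by $w$. For $q<2$ the estimate holds for every admissible choice of edge lengths. For $p>2$ the lengths are determined by the heat kernel.

\subsection{Exponents below 2}

\begin{proposition}[Obstacle estimate]\label{prop:below}
Let $b\preceq w$ and $\ell:E\to(0,\infty)$ satisfy $\sum_{e\ni x}b_e\ell_e^2\leq m(x)$ for all $x$. For $1<q<2$ and $h:V\to\M$,
\[
 \sum_eb_e\ell_e^{2-q}\norm{\mathcal Rh(e)}_q^q\lesssim_q\norm h_q^q.
\]
\end{proposition}

\begin{proof}
Fix $\eps>0$, and put $A=L^{1/2}+\eps I$ and $Th=\ell^{-1}\nabla A^{-1}h$. We regard $Th$ as an element of the algebra of $\M$-valued functions on $\{e:b_e>0\}$, with the trace $\sum_eb_e\ell_e^2\,\tau$. Since $b\preceq w$,
\begin{equation}\label{eq:T2}
 \norm{Th}_2^2\leq\cE_w(A^{-1}h)=\norm{L^{1/2}A^{-1}h}_2^2\leq\norm h_2^2.
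\end{equation}
We claim that
\begin{equation}\label{eq:weak}
 \sN(Th;\lambda)\leq2\norm h_1/\lambda\qquad(h\geq0,\ \lambda>0).
\end{equation}

Let $u$ minimize $\frac12\langle Au,u\rangle-\langle h-\lambda1,u\rangle$ over the closed cone of functions from $V$ to the positive part of $L_2(\M)$. A minimizer exists because $A$ is bounded and $A\geq\eps I$. This cone is self-dual. Hence $z=Au-h+\lambda1$ satisfies $z(x)\geq0$ and $\tau(z(x)u(x))=0$ for every $x$. If $s(x)$ is the support projection of $u(x)$, it follows that $z(x)s(x)=s(x)z(x)=0$. Thus $g=h-Au=\lambda1-z$ satisfies, at every point,
\[
 g\leq\lambda1,\qquad g=\lambda s+(1-s)g(1-s).
\]
The formula $L^{1/2}=(2\sqrt\pi)^{-1}\int_0^\infty(I-P_t)t^{-3/2}\,dt$ shows that the off-diagonal entries of $A$ are nonpositive. Since $1-s(x)$ annihilates $u(x)$, we get $(1-s)(Au)(1-s)\leq0$. Therefore $(1-s)g(1-s)\geq0$, and so $\lambda s\leq g\leq\lambda1$.

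The function $L^{1/2}u$ has mean zero, so $\norm g_1\leq\norm h_1$. Consequently,
\[
 \norm g_2^2\leq\lambda\norm h_1,\qquad\sum_xm(x)\tau(s(x))\leq\norm h_1/\lambda.
\]
Now $Th=Tg+\ell^{-1}\nabla u$. For $e=(x,y)$, the support of $\nabla u(e)$ has trace at most $\tau(s(x))+\tau(s(y))$. The hypothesis on $\ell$ therefore gives $\sN(\ell^{-1}\nabla u;0)\leq\norm h_1/\lambda$. By \eqref{eq:T2} we also have $\sN(Tg;\lambda)\leq\norm h_1/\lambda$. Inequality \eqref{eq:N} proves \eqref{eq:weak}.

For $h\geq0$, split $h$ spectrally at height $\lambda$. By \eqref{eq:N}, \eqref{eq:T2} and \eqref{eq:weak},
\[
 \sN(Th;2\lambda)\leq2\lambda^{-1}\norm{h\1_{(\lambda,\infty)}(h)}_1+\lambda^{-2}\norm{h\1_{[0,\lambda]}(h)}_2^2.
\]
Integration against $\lambda^{q-1}d\lambda$ gives $\norm{Th}_q\lesssim_q\norm h_q$. A general $h$ is a combination of four positive functions of no larger norm. Finally $\nabla A^{-1}\to\mathcal R$ as $\eps\to0$, because $\nabla$ annihilates constants.
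\end{proof}

\subsection{Exponents above 2}

For $e=(x,y)$ define
\[
 H_t(e)^2=\sum_z\Bigl(\sqrt{P_t(x,z)}-\sqrt{P_t(y,z)}\Bigr)^2,\qquad
 \rho_e^2=\int_0^\infty H_t(e)^2\,dt.
\]
For $a\preceq w$, apply Lemma~\ref{lem:entropy} to each singleton $\{z\}$. This gives
\begin{equation}\label{eq:rho-sum}
 \sum_ea_e\rho_e^2\leq\sum_z\int_0^\infty\cE_w\Bigl(\sqrt{P_t\1_{\{z\}}}\Bigr)\,dt
 \leq\frac14\sum_zm(z)\log\frac1{m(z)}\leq\frac14\log n.
\end{equation}
In particular $0<\rho_e<\infty$, as one sees by taking $a=w$.

Let $(X_t)_{t\geq0}$ be the stationary Markov chain with semigroup $P_t$. Write $\E_x$ for expectation conditioned on $X_0=x$, and put $\cG_t=\sigma(X_s:s\geq t)$. Call an $\M$-valued process $\beta$ \emph{admissible} if it is bounded and jointly Bochner measurable, vanishes outside a bounded time interval, and $\beta_t$ is $\cG_t$-measurable for each $t$. Set
\[
 U\beta(x)=\E_x\int_0^\infty\beta_t\,dt,\qquad
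 S_t(\beta)=\int_t^\infty\beta_s^*\beta_s\,ds.
\]

\begin{lemma}[Path-space estimate]\label{lem:path}
If $a\preceq w$, $2<p<\infty$ and $\beta$ is admissible, then
\[
 \sum_ea_e\rho_e^{2-p}\norm{\nabla U\beta(e)}_p^p\lesssim_p\E\,\tau\bigl(S_0(\beta)^{p/2}\bigr).
\]
\end{lemma}

\begin{proof}
We first prove two endpoint bounds. Let $v_t(z)=\E[\beta_t\mid X_t=z]$. By the Markov property, $U\beta=\int_0^\infty P_tv_t\,dt$. The spectral theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:U2}
 \cE_a(U\beta)\leq\Bigl\|\int_0^\infty L^{1/2}P_tv_t\,dt\Bigr\|_2^2
 \leq\int_0^\infty\norm{v_t}_2^2\,dt\leq\E\int_0^\infty\norm{\beta_t}_2^2\,dt.
\end{equation}
Next, let $\xi$ be a unit vector in a Hilbert space on which $\M$ acts. Jensen's inequality and the Markov property give $\sum_zP_t(x,z)\norm{v_t(z)\xi}^2\leq\E_x\norm{\beta_t\xi}^2$. Factor $P_t(x,z)-P_t(y,z)$ as a difference of two squares. For $e=(x,y)$ we obtain
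\[
 \norm{\nabla P_tv_t(e)\xi}\leq H_t(e)\bigl(2\E_x\norm{\beta_t\xi}^2+2\E_y\norm{\beta_t\xi}^2\bigr)^{1/2}.
\]
Integration in $t$ shows that
\begin{equation}\label{eq:Uinfty}
 S_0(\beta)\leq\lambda^21\text{ almost surely}
 \quad\Longrightarrow\quad
 \norm{\nabla U\beta(e)}_\infty\leq2\lambda\rho_e.
\end{equation}

We now decompose $\beta$. Write $S_t=S_t(\beta)$. This operator is $\cG_t$-measurable, and $\dot S_t=-\beta_t^*\beta_t$. For $c>0$, the process $\beta^{(c)}_t=c\beta_t(c+S_t)^{-1}$ is admissible, and
\begin{equation}\label{eq:rational}
 S_0(\beta^{(c)})=c^2\int_0^\infty\frac d{dt}(c+S_t)^{-1}\,dt
 =c1-c^2(c+S_0)^{-1}\leq c1.
\end{equation}
Fix $k=\lceil p/4\rceil$. By partial fractions, there are numbers $\gamma_1,\ldots,\gamma_k$, depending only on $k$, such that for every $\lambda>0$,
\[
 \psi_\lambda(s):=\prod_{j=1}^k\frac s{s+j\lambda^2}
 =1-\sum_{j=1}^k\gamma_j\frac{j\lambda^2}{s+j\lambda^2}.
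\]
Thus $\beta=\beta'+\beta''$, where $\beta'=\sum_j\gamma_j\beta^{(j\lambda^2)}$ and $\beta''_t=\beta_t\psi_\lambda(S_t)$. By \eqref{eq:Uinfty} and \eqref{eq:rational}, $\norm{\nabla U\beta'(e)}_\infty\leq C_k\lambda\rho_e$, where $C_k=2\sum_j|\gamma_j|\sqrt j$.

Let $G_\lambda(s)=\int_0^s\psi_\lambda^2$. Then $G_\lambda(s)\leq s\min\{1,s/\lambda^2\}^{2k}$. The chain rule under the trace gives
\[
 \int_0^\infty\norm{\beta''_t}_2^2\,dt
 =-\int_0^\infty\tau\bigl(\psi_\lambda(S_t)^2\dot S_t\bigr)\,dt=\tau\bigl(G_\lambda(S_0)\bigr).
\]
Use the trace $\sum_ea_e\rho_e^2\,\tau$ on $\M$-valued functions on $\{e:a_e>0\}$. Then \eqref{eq:N} and \eqref{eq:U2} imply
\[
 \sN\bigl(\rho^{-1}\nabla U\beta;(C_k+1)\lambda\bigr)
 \leq\lambda^{-2}\cE_a(U\beta'')\leq\lambda^{-2}\,\E\,\tau\bigl(G_\lambda(S_0)\bigr).
\]
Integrate against $\lambda^{p-1}d\lambda$. The lemma follows because
\[
 \int_0^\infty\lambda^{p-3}G_\lambda(s)\,d\lambda
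 \leq\Bigl(\frac1{p-2}+\frac1{4k+2-p}\Bigr)s^{p/2}.\qedhere
\]
\end{proof}

\begin{proposition}[Entropy-weighted estimate]\label{prop:above}
If $a\preceq w$, $2<p<\infty$ and $h:V\to\M$, then
\[
 \Bigl(\sum_ea_e\norm{\mathcal Rh(e)}_p^2\Bigr)^{1/2}\lesssim_p(\log n)^{1/2-1/p}\norm h_p.
\]
\end{proposition}

\begin{proof}
By reversibility, $M_t=P_th(X_t)=\E[h(X_0)\mid\cG_t]$ is a reverse martingale. For an integer $N\geq1$, consider the admissible process
\[
 \beta_t=t^{-1/2}(M_t-M_{2t})\1_{[2^{-N},2^N]}(t).
\]
Then
\[
 S_0(\beta)=\int_1^2\sum_{j=-N}^{N-1}|M_{2^js}-M_{2^{j+1}s}|^2\,\frac{ds}s.
\]
The noncommutative Burkholder--Gundy inequality \cite{PX} states that, for $2\leq p<\infty$, the differences $d_j$ of a finite martingale $x$ satisfy $\norm{(\sum_jd_j^*d_j)^{1/2}}_p\lesssim_p\norm x_p$. Apply it for each $s$, and use the triangle inequality in $L_{p/2}$. This gives $\E\,\tau(S_0(\beta)^{p/2})\lesssim_p\norm h_p^p$.

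On the other hand, as $N\to\infty$,
\[
 U\beta=\int_{2^{-N}}^{2^N}(P_{2t}-P_{4t})h\,\frac{dt}{\sqrt t}
 \longrightarrow\sqrt\pi\Bigl(\frac1{\sqrt2}-\frac12\Bigr)L^{-1/2}h.
\]
Lemma~\ref{lem:path} therefore yields $\sum_ea_e\rho_e^{2-p}\norm{\mathcal Rh(e)}_p^p\lesssim_p\norm h_p^p$. By H\"older's inequality,
\[
 \sum_ea_e\norm{\mathcal Rh(e)}_p^2
 \leq\Bigl(\sum_ea_e\rho_e^2\Bigr)^{1-2/p}\Bigl(\sum_ea_e\rho_e^{2-p}\norm{\mathcal Rh(e)}_p^p\Bigr)^{2/p}.
\]
Now use \eqref{eq:rho-sum}.
\end{proof}

\subsection{Deduction of the embedding theorem}

For a weight $b$ and $g:E\to\M$, let $u:V\to\M$ be the solution, unique up to an additive constant, of
\begin{equation}\label{eq:Poisson}
 \sum_ew_e\nabla u(e)\nabla\varphi(e)=\sum_eb_eg(e)\nabla\varphi(e)
 \qquad\text{for all }\varphi:V\to\R.
\end{equation}
Put $\Pi_bg=\nabla u$. This operator does not involve a measure on $V$.

\begin{theorem}[Transfer between dominated weights]\label{thm:operator}
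If $a\preceq w$, $b\preceq w$, $1<p<\infty$ and $p\neq2$, then
\[
 \sum_ea_e\norm{\Pi_bg(e)}_p^2\lesssim_p(\log n)^{|1-2/p|}\sum_eb_e\norm{g(e)}_p^2.
\]
\end{theorem}

\begin{proof}
Let $p>2$ and $q=p/(p-1)$. By continuity and homogeneity we may assume that $\ell_e=\norm{g(e)}_p>0$ for all $e$ and that $\sum_eb_e\ell_e^2=1/4$. Choose the probability measure
\[
 m(x)=\sum_{e\ni x}b_e\ell_e^2+\frac1{2n}.
\]
Put $h=L^{1/2}u$, so that $\Pi_bg=\mathcal Rh$. For every $h':V\to\M$, equation \eqref{eq:Poisson}, H\"older's inequality and Proposition~\ref{prop:below} give
\begin{align*}
 \Bigl|\sum_xm(x)\tau\bigl(h(x)h'(x)\bigr)\Bigr|
 &=\Bigl|\sum_eb_e\tau\bigl(g(e)\mathcal Rh'(e)\bigr)\Bigr|\\
 &\leq\Bigl(\sum_eb_e\ell_e^2\Bigr)^{1/p}\Bigl(\sum_eb_e\ell_e^{2-q}\norm{\mathcal Rh'(e)}_q^q\Bigr)^{1/q}
 \lesssim_p\norm{h'}_q.
\end{align*}
Hence $\norm h_p\lesssim_p1$, and Proposition~\ref{prop:above} proves the assertion.

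The case $p<2$ follows by duality, with $a$ and $b$ interchanged. Indeed, \eqref{eq:Poisson} shows that for all $g,g':E\to\M$,
\[
 \sum_ea_e\tau\bigl(g'(e)\Pi_bg(e)\bigr)
 =\sum_ew_e\tau\bigl(\Pi_ag'(e)\Pi_bg(e)\bigr)
 =\sum_eb_e\tau\bigl(\Pi_ag'(e)g(e)\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:p}]
The case $p=2$ is trivial. Otherwise, let $f:V\to\M$ be injective and let $a\preceq w$. Apply Theorem~\ref{thm:operator} with $b=w$ and $g=\nabla f$. Since $\Pi_w\nabla f=\nabla f$, the conclusion is \eqref{eq:LLR} for $d(e)=\norm{\nabla f(e)}_p$, with $D\lesssim_p(\log n)^{|1/2-1/p|}$.
\end{proof}

\section{Optimality and consequences}\label{sec:opt}

The lower bounds come from two known examples, the cube \cite{Enflo} and the diamond graph \cite{NewRab}. We state them for a class of targets that includes Hilbert space. A Banach space $Y$ is \emph{$2$-convex} if there is $c>0$ such that
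\begin{equation}\label{eq:convex}
 \norm{u+v}^2+c\norm{u-v}^2\leq2\norm u^2+2\norm v^2\qquad(u,v\in Y).
\end{equation}

\begin{proposition}[Cubes and diamonds]\label{prop:lower}
Suppose that $1\leq p<2$ and $Y$ has type $2$, or that $2<p<\infty$ and $Y$ is $2$-convex. Then $c_Y^n(\ell_p)\gtrsim_Y(\log n)^{|1/2-1/p|}$.
\end{proposition}

\begin{proof}
Let $F$ be a noncontracting $D$-Lipschitz map into $Y$. For $p<2$, take the domain $\{0,1\}^k\subseteq\ell_p$. A space of type $2$ has Enflo type $2$ \cite{IVV}. Comparing diagonals with edges gives $k^{2/p}\lesssim_YkD^2$. Take $k=\lfloor\log_2n\rfloor$.

For $p>2$, put $\eps=k^{-1/p}$ and begin with one edge of length $1$ in $\ell_p$. In each of $k$ rounds, replace every edge $\{u,v\}$, of length $r$ say, by the four edges joining $u$ and $v$ to
\[
 z_\pm=\frac{u+v}2\pm\frac{\eps r}2\,\mathbf e,
\]
where $\mathbf e$ is a coordinate vector not used before. After $j$ rounds there are $4^j$ edges, each of length $2^{-j}(1+\eps^p)^{j/p}$. The final se<br>t has at most $4^k+2$ points.

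Apply \eqref{e<br>q:convex} along each of the paths $u,z_\pm,v$ and average. This bounds $\norm{F(u)-F(v)}^2+c\norm{F(z_+)-F(z_-)}^2$ by the sum of the squared increments of $F$ over the four new edges. Thus the sum of squared increments over all edges grows by at least $c\eps^2$ in each round. After $k$ rounds it is at most $3D^2$. Hence $3D^2\geq ck^{1-2/p}$, and we take $k\asymp\log n$.
\end{proof}

An infinite-dimensional $L_p(\M)$ contains $\ell_p^k$ isometrically for every $k$. Proposition~\ref{prop:lower} with $Y=\ell_2$ thus completes the proofs of Theorems~\ref{thm:one} and~\ref{thm:p}.

\begin{corollary}[Exponents on opposite sides of 2]\label{cor:opposite}
Let $1<p,r<\infty$ satisfy $p\leq2\leq r$ or $r\leq2\leq p$. For $X\in\{L_p,S_p\}$, $Y\in\{L_r,S_r\}$ and $n\geq3$,
\[
 c_Y^n(X)\asymp_{p,r}(\log n)^{|1/2-1/p|}.
\]
\end{corollary}

\begin{proof}
The space $Y$ contains $\ell_2$, so Theorem~\ref{thm:p} gives the upper bound. For $r\geq2$ it has type $2$, and for $1<r\leq2$ it is $2$-convex \cite{BCL}. Apply Proposition~\ref{prop:lower}.
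\end{proof}

\begin{corollary}[The range of the $X_p$ inequality]\label{cor:Xp}
For $2<q<p<\infty$ and $n\geq3$,
\[
 \Bigl(\frac{\log n}{\log\log n}\Bigr)^{\frac{(p-q)(q-2)}{q^2(p-2)}}
 \lesssim_{p,q}c_{L_p}^n(S_q)\lesssim_q(\log n)^{\frac12-\frac1q}.
\]
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm:p}. For the lower bound, the metric $X_p$ inequality shows that the grid $\{1,\ldots,k\}^k\subseteq\ell_q^k$ has $L_p$ distortion $\gtrsim_{p,q}k^{(p-q)(q-2)/(q^2(p-2))}$; see \cite{Naor}. Take $k\asymp\log n/\log\log n$.
\end{proof}

\section{Further remarks and comparison with previous work}\label{sec:context}

\subsection{Earlier bounds}

For commutative $L_p$ with $1\leq p\leq2$, the bound $O(\sqrt{\log n})$ is proved in \cite{CNR}. For $p>2$, Naor and Ren obtained $O(p^3\sqrt{\log n}\log\log n)$ \cite{NR}. On the noncommutative side, related work treats dimension reduction in $S_1$ \cite{NPS}, its metric cotype \cite{JLW}, and the distortion of expanders in $S_p$ \cite{GJXZ}. We know of no earlier bound $o(\log n)$ for arbitrary $n$-point subsets of $S_1$.

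\subsection{Origin of the ingredients}

Lemma~\ref{lem:displacement} is a version of the classical principle that entropy controls the speed of a reversible chain; see \cite{Varopoulos}. Entropy is used to control gradients of heat kernels in \cite{BDKY}. The role of $\log n$ in \eqref{eq:rho-sum} was suggested by the work on localization of electrical flows \cite{SRS,GNS}, which bounds the entrywise absolute value of the operator $\Pi_w$ of Theorem~\ref{thm:operator}.

The proof of Proposition~\ref{prop:resolvent} is the standard Stroock--Varopoulos computation. Mazur maps on bounded clusters, followed by truncation and gluing, are used in \cite{NR}. Telescoping an entropy across scales is in the spirit of measured descent \cite{KLMN}. What is specific to Section~\ref{sec:one} is the way these are combined. The exponent of the power map is so close to $1$ that the map loses only a constant on each cluster, and the passage to Hilbert space is made after smoothing, one time scale at a time.

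The obstacle problem in Proposition~\ref{prop:below} is the idea of Ouyang, Spector and Stockdale \cite{OSS}. It was applied to manifolds in \cite{CJLL} and to graphs in \cite{Wang}. Here it is adapted to operator-valued functions and to a dominated weight. The decomposition in Lemma~\ref{lem:path} replaces a stopping time, as in the interpolation theory of noncommutative martingale Hardy spaces \cite{Randri}.

\subsection{What remains open}

We do not know whether the factor $\log\log n$ in Theorem~\ref{thm:one} is necessary. Its square enters the energy bound \eqref{eq:local-energy}, once through $1/(q-1)$ and once through the number of time scales. Our estimates also do not determine the exponent in Corollary~\ref{cor:Xp}. For fixed $p$, the two exponents there agree to first order as $q\downarrow2$, but they differ for every $q>2$.

\end{document}
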